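# The exponent 1/2 in the Anantharaman–Léautaud decay theorem is optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anantharaman and Léautaud proved that if the Schrödinger equation is observable from a bounded damping, then damped waves decay like $t^{-1/2}$. They asked whether this is optimal, in general and on the torus. We show that the exponent cannot be improved, even for continuous dampings on smooth closed surfaces. In contrast, on a flat two-torus it can be improved for every bounded damping that is bounded below on an open set.

## 1. Introduction

Let $S$ be a closed connected Riemannian manifold and let $0\le b\in L^\infty(S)$. Unmarked norms are $L^2$ norms. The equation $\partial_t^2u-\Delta u+b\,\partial_tu=0$ *decays at rate* $t^{-\alpha}$ if all its solutions satisfy
$$\|\nabla u(t)\|+\|\partial_tu(t)\|\le Ct^{-\alpha}\big(\|u(0)\|_{H^2}+\|\partial_tu(0)\|_{H^1}\big),\qquad t>0.$$
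Let $\alpha(S,b)$ be the supremum of such $\alpha$. The Schrödinger equation is *observable in time $T$* if
$$\|u\|^2\le C\int_0^T\|\sqrt b\,e^{it\Delta}u\|^2\,dt\qquad\text{for all }u\in L^2(S).\tag{1}$$

Anantharaman and Léautaud [AL, Theorem 2.3] proved that (1) implies decay at rate $t^{-1/2}$. By [BZ2], this applies to every nonzero $b$ on the flat two-torus. The third open question of [AL] asks whether this rate is optimal.

### Previous results

- For the indicator of a strip in the torus, $\alpha=2/3$ (Nonnenmacher's appendix to [AL], and Stahn [St]). To my knowledge, no slower decay was known for a bounded damping satisfying (1) on a closed manifold.
- Exponents above $1/2$ are known on the torus under assumptions on how $b$ vanishes [AL, DK, Su, DKP].
- Kleinhenz and Wang [KW] pointed out that no bounded damping was known in the gap $(1/2,2/3)$. They obtained these exponents with *unbounded* dampings, to which the theorem of [AL] does not apply.
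- Deng [D], answering a question of Kleinhenz [K], proved decay $o(t^{-1/2})$ for every nonzero bounded damping on the square torus. His result gives no gain in the exponent.

### New results

**Theorem A.** *Let $S$ be any closed connected smooth surface, let $T>0$, and let $M\ge34$ with $M\equiv2\pmod 4$. There are a $C^\infty$ metric on $S$ and a continuous function $b:S\to[0,1]$, smooth outside one point, such that (1) holds and*
$$\frac12\le\alpha(S,b)\le\frac12+\frac1{2M-62}.$$

Thus no exponent larger than $1/2$ is valid in the theorem of [AL]. Products with a closed manifold give the same conclusion in every dimension at least two.

On a flat two-torus, only finitely many directions carry a closed geodesic that misses a given nonempty open set. Indeed, the strands of a long closed geodesic are closely spaced.

**Theorem B.** *Let $\mathbb T$ be any flat two-torus, and let $0\le b\in L^\infty(\mathbb T)$ satisfy $b\ge c>0$ on a nonempty open set $\omega$. Suppose that at most $M\ge1$ unoriented directions carry a closed geodesic missing $\omega$. Then*
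$$\alpha(\mathbb T,b)\ge\frac12+\frac1{8M+6}.$$
*In particular, $\alpha(\mathbb T,b)>1/2$ for every nonzero continuous damping.*

In Theorem A, $M$ is the number of families of closed geodesics used in the construction. I do not claim a single example with $\alpha=1/2$ exactly, nor a gain on flat tori that is uniform in $b$.

### Method

The starting point is the idea of Arnaiz and Rivière [AR]. When the principal flow does not carry mass to the damping, one averages along that flow and commutes with symbols invariant under it. The averaged selfadjoint lower-order term then generates a second dynamics, which governs the resolvent.

We use this averaged term as a design parameter. On our families of closed geodesics it is an operator $-\mu\partial_s^2+\nu$ in the transverse variable $s$. We prescribe $\mu$, with either sign, separately on $M$ families that cross in a flat disc.

Since each $\mu$ is nonzero, the second dynamics gives observability. Since the signs differ, the waves excited by a periodic array of sources can cancel to high order on the array itself. We put damping on the array, where it absorbs very little. This resembles the Borrmann effect in X-ray diffraction.

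## 2. Preliminaries

Put
$$A_\lambda=-\Delta-\lambda^2,\qquad P_\lambda=A_\lambda+i\lambda b,\qquad R(\lambda)=\|P_\lambda^{-1}\|_{L^2\to L^2}.$$
We use stationary phase, the semiclassical calculus and semiclassical measures as in [Z], together with two quoted results.

**(F1)** [AL, Proposition 2.4]. Suppose $b\ge c>0$ on a nonempty open set. Then $P_\lambda$ is invertible for $\lambda>0$, and decay at rate $t^{-\alpha}$ holds if and only if $R(\lambda)=O(\lambda^{1/\alpha-1})$ as $\lambda\to+\infty$.

**(F2)** [Mi, Theorem 5.1]. Suppose
$$\|u\|^2\le C_1\|(-\Delta-E)u\|^2+C_2\|\sqrt b\,u\|^2$$
for all $E\in\mathbb R$ and $u\in H^2$. Then (1) holds for every $T>\pi\sqrt{C_1}$.

The next lemma allows a quasimode to have a large error, provided the error lies in the damped region.

**Lemma 1.** *If $u\in H^2$ and $A_\lambda u=f+\sqrt b\,g$, then*
$$\|u\|\le R(\lambda)\|f\|+\sqrt{R(\lambda)/\lambda}\,\big(\|g\|+\lambda\|\sqrt b\,u\|\big).$$

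*Proof.* Let $\|\psi\|=1$ and $w=(P_\lambda^*)^{-1}\psi$. Then $\|w\|\le R(\lambda)$ and
$$\lambda\|\sqrt b\,w\|^2=|\operatorname{Im}\langle\psi,w\rangle|\le R(\lambda).$$
Now use $\langle u,\psi\rangle=\langle P_\lambda u,w\rangle=\langle f,w\rangle+\langle g+i\lambda\sqrt b\,u,\sqrt b\,w\rangle$. ∎

## 3. Model spheres and their averaged operators

Fix $\ell=10$. A *profile* is a smooth function $J$ on $[0,\ell]$, positive in the interior, with $J=t$ near $0$, $J=\ell-t$ near $\ell$, and $J=1$ on $[4,6]$. The metric
$$dt^2+J(t)^2d\phi^2,\qquad\phi\in\mathbb R/2\pi\mathbb Z,$$
defines a smooth sphere $\Sigma_J$ which is flat near its poles. Let $\gamma$ be the closed geodesic $\{\phi=0\text{ or }\pi\}$. Away from the poles,
$$J^{1/2}(-\Delta)J^{-1/2}=-\partial_t^2+Q_t,\qquad Q_t=-J^{-2}\partial_\phi^2+W,\qquad W=\frac{(\sqrt J)''}{\sqrt J}.$$
For small $\tau>0$, set
$$\mu(J)=\int_\tau^{\ell-\tau}J^{-2}\,dt-\frac2\tau,\qquad \nu(J)=\int_\tau^{\ell-\tau}W\,dt+\frac1{2\tau}.\tag{2}$$
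These numbers do not depend on $\tau$. The operator $-\mu\partial_\phi^2+\nu$ is the finite part of $\int_0^\ell Q_t\,dt$.

**Lemma 2.** *Given real numbers $\mu_1,\dots,\mu_M$, there are profiles $J_j$ with $\mu(J_j)=\mu_j$ and with $\nu(J_j)$ independent of $j$.*

*Proof.* Start with a profile symmetric about $5$ such that $J=t$ on $[0,\tau]$, $J\ge\tau$ on $[\tau,\tau+\tau^2]$, and $J=1$ on $[\tau+\tau^2,5]$. Then $\mu(J)\le\ell+2-2/\tau$, which is less than $\mu_j$ for small $\tau$. Add to $J^{-2}$ a nonnegative bump supported in $(1,2)$ to obtain $\mu=\mu_j$.

On $(2,3)$, replace $J^{-2}=1$ by $1+\zeta$, where $\zeta\in C_c^\infty(2,3)$, $\int\zeta=0$ and $|\zeta|\le1/2$. This preserves $\mu$. Since $W=(J'/2J)'+(J'/2J)^2$, it increases $\nu$ by
$$\frac1{16}\int\frac{\zeta'^2}{(1+\zeta)^2}\,dt.$$
This quantity takes every nonnegative value: choose $\zeta$ rapidly oscillating, then multiply it by a number in $[0,1]$. So all the $\nu(J_j)$ can be raised to a common value. ∎

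Near the point $(t,\phi)=(5,0)$, use the Euclidean coordinates $(y,s)=(t-5,\phi)$. For $0<d<1$, let $D$ be the disc $y^2+s^2<d^2$, and let $\mathcal T_d$ be the union of the closed meridians meeting $\overline D$. Call $\lambda>0$ *admissible* if
$$2\ell\lambda-\nu/\lambda\in(2\mathbb Z+1)\pi.\tag{3}$$
There are arbitrarily large admissible $\lambda$.

**Lemma 3.** *Let $p\in C_c^{14}(-d,d)$ and $G\in C_c^{12}(D)$ satisfy*
$$\int G(y,s)\,dy=-2\mu\,p''(s).\tag{4}$$
*Fix a neighbourhood of $\mathcal T_d$. For large admissible $\lambda$ there is $U\in H^2(\Sigma_J)$, supported in that neighbourhood, with*
$$A_\lambda U=Ge^{i\lambda y}+O_{L^2}(\lambda^{-1}),\qquad U|_D=p(s)e^{i\lambda y}+O_{L^\infty}(\lambda^{-1}).$$

*Proof.* **Away from the poles.** Parametrize the closed meridians by arclength $z\in[0,2\ell]$. On the first leg, $(z,s)=(t,\phi)$. On the second, $(z,s)=(2\ell-t,\phi-\pi)$. Set
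$$U_0=\epsilon\,J^{-1/2}e^{i\lambda z}\Big(p(s)+\frac{a(z,s)}{2i\lambda}\Big),\qquad \partial_za=Q_tp-G,$$
with $\epsilon=1$ on the first leg and $\epsilon=-i$ on the second. Here $G=0$ on the second leg. Direct computation gives $A_\lambda U_0=Ge^{i\lambda z}+O(\lambda^{-1})$, locally uniformly away from the poles.

Put $\mathcal K=\partial_\phi^2+\frac14$. Near a pole $z=z_0$ we have $Q_t=-(z-z_0)^{-2}\mathcal K$. On each side of the pole, therefore,
$$a=\frac{\mathcal Kp}{z-z_0}+B(s).$$
Fix the integration constants by taking $B=0$ at $z=0^+$ and requiring the same $B$ on both sides of $z=\ell$. Then $a$ is $C^{12}$ and supported in $|s|<d$. By (2) and (4), the value of $B$ at $z=2\ell^-$ is
$$2(-\mu p''+\nu p)-\int G\,dy=2\nu p.\tag{5}$$

**At the poles.** In a flat cap with polar coordinates $(r,\phi)$, the function
$$H[h]=\sqrt{\frac\lambda{2\pi}}\int_0^{2\pi}h(\vartheta)\,e^{i\lambda r\cos(\phi-\vartheta)}\,d\vartheta$$
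solves $A_\lambda H[h]=0$. For $h$ bounded in $C^{12}$ and $r$ in a compact subset of $(0,\infty)$, stationary phase gives
$$\sqrt r\,H[h]=e^{i\lambda r-i\pi/4}\Big(h+\frac{\mathcal Kh}{2i\lambda r}\Big)(\phi)+e^{-i\lambda r+i\pi/4}\Big(h-\frac{\mathcal Kh}{2i\lambda r}\Big)(\phi+\pi)+O(\lambda^{-2}).$$
The $r$-derivative of the remainder is $O(\lambda^{-1})$.

At the pole $t=\ell$, take
$$h(\vartheta)=e^{i\lambda\ell-i\pi/4}\Big(p+\frac B{2i\lambda}\Big)(\vartheta-\pi),$$
with the value of $B$ at that pole. Then $H[h]$ matches both legs of $U_0$ to the stated accuracy.

At the pole $t=0$, take $h=e^{i\pi/4}p$. This matches the first leg. By (5) it also matches the second, because (3) gives
$$-e^{2i\lambda\ell}\Big(1+\frac\nu{i\lambda}\Big)=1+O(\lambda^{-2}).$$

**Gluing.** Join $U_0$ to the two functions $H[h]$ with fixed radial cutoffs. The commutator errors are $O(\lambda^{-1})$.

At positive distance from $\mathcal T_d$, the phase of $H[h]$ is nonstationary on $\operatorname{supp}h$, so $H[h]$ and its gradient are $O(\lambda^{-1})$ there. We may therefore multiply by a cutoff which equals $1$ near $\mathcal T_d$ and is supported in the given neighbourhood. Finally, multiply by $e^{-5i\lambda}$. ∎

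## 4. The surface and its observability

### Directions and coefficients

Write $M=4n+2$ and $q=5^n$. By the two-squares theorem, the set
$$\Theta=\{\theta\in q^{-1}\mathbb Z^2:|\theta|=1\}$$
has $4(2n+1)=2M$ elements. Write them as $\pm\theta_1,\dots,\pm\theta_M$.

Homogeneous polynomials of degree $M-2$ on $\mathbb R^2$ form a space of dimension $M-1$. Hence there is a nonzero real vector $(c_j)$ with $\sum_jc_j\Pi(\theta_j)=0$ for all such polynomials $\Pi$.

Every $c_j$ is nonzero. Indeed, if $c_i=0$, testing with $\Pi(\theta)=\prod_{l\ne i,j}\theta\cdot\theta_l^\perp$ gives $c_j=0$ for each $j\ne i$.

Put $c_{\pm\theta_j}=c_j$. Since $|\theta|=1$, $M$ is even, and odd polynomials cancel by symmetry, we obtain
$$\sum_{\theta\in\Theta}c_\theta\Pi(\theta)=0\quad\text{for every polynomial }\Pi\text{ of degree at most }M-1.\tag{6}$$
By Lemma 2, choose model spheres $\Sigma_j$, with closed geodesics $\gamma_j$, such that
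$$\mu_j=1/c_j,\qquad\nu_1=\dots=\nu_M.\tag{7}$$
They all have the same admissible frequencies.

### The metric

In a coordinate disc of $S$, choose smooth simple closed curves $C_1,\dots,C_M$ which meet only at two points $o,o'$. Require that, in suitable coordinates centred at each of these points, $C_j$ is the line $\mathbb R\theta_j$. For example, take great circles through two antipodal points of a sphere and delete a small disc that they miss.

Both $\gamma_j$ and $C_j$ have annular neighbourhoods. Choose a diffeomorphism between such neighbourhoods, taking $\gamma_j$ to $C_j$, with these properties:

- near $(5,0)$ it is $(y,s)\mapsto y\theta_j+s\theta_j^\perp$, in the coordinates at $o$;
- near $(5,\pi)$ it is a Euclidean isometry onto a neighbourhood of $o'$.

If the annuli are thin, their images overlap only near $o$ and $o'$, where the transported metrics agree. Shrink the annuli slightly and extend the metric to $S$. From now on we identify a neighbourhood of $C_j$ with a neighbourhood of $\gamma_j$ in $\Sigma_j$. Let $\Gamma=\bigcup_jC_j$.

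### Non-concentration

The next proof uses the commutator idea of [AR]. Related non-concentration results appear in [BZ1, W].

**Proposition 4.** *For every $\delta>0$ there is a neighbourhood $\mathcal U$ of $\Gamma$ such that*
$$\|u\|_{L^2(\mathcal U)}^2\le\delta\big(\|u\|^2+\|(-\Delta-E)u\|^2\big)\qquad(u\in H^2(S),\ E\in\mathbb R).$$

*Proof.* **Reduction to one orbit.** Suppose not. Then there are $u_i,E_i$ with $\|u_i\|^2+\|(-\Delta-E_i)u_i\|^2=1$, such that $u_i$ has mass at least $\delta$ in neighbourhoods shrinking to $\Gamma$.

If a subsequence of $E_i$ were bounded above, the corresponding $u_i$ would be bounded in $H^1$, hence precompact in $L^2$. This is impossible because $\Gamma$ is a null set. Thus $E_i=h^{-2}\to\infty$. We drop the index and write $A=-\Delta-h^{-2}$.

A subsequence has a semiclassical measure $\mathfrak m$ on the unit cotangent bundle. It is invariant under the geodesic flow and has mass at least $\delta$ over $\Gamma$. By invariance, the covectors over $C_j$ that are transverse to $C_j$ form a null set. Hence $\mathfrak m(\hat\gamma)>0$ for one of the two orbits $\hat\gamma$ over some $C_j$. We work on $\Sigma_j$ and derive a contradiction.

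**A slowly moving coordinate.** Let $X$ be the Hamiltonian field of $|\xi|^2/2$. Let $\eta$ be the angular momentum, the symbol of $hD_\phi=-ih\partial_\phi$. Then $X\eta=0$, and $d\eta\ne0$ along $\hat\gamma$.

Near $\hat\gamma$, define $\sigma_0$ to be $\phi$ away from the poles and $\arg\xi$ near the poles. Both angles are taken modulo $\pi$ and close to $0$. Interpolate between them with a radial partition of unity inside flat caps of radius $\tau$.

On $\{\eta=0\}$ the two angles agree and are constant along the flow. Therefore $X\sigma_0=\eta\beta_0$ with $\beta_0$ smooth. Outside the caps, $\beta_0=J^{-2}$. A unit-speed chord of a cap changes $\phi$ modulo $\pi$ by $-2\arcsin(\eta/\tau)$. Hence
$$\int_{\hat\gamma}\beta_0=2\int_\tau^{\ell-\tau}J^{-2}\,dt-\frac4\tau=2\mu_j.$$
Since $\hat\gamma$ has length $2\ell$, there is a smooth $k$ with $Xk=\mu_j/\ell-\beta_0$ on $\hat\gamma$. The function $\sigma=\sigma_0+\eta k$ satisfies
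$$X\sigma=\eta\beta,\qquad\beta|_{\hat\gamma}=\mu_j/\ell\ne0.$$

Locally, $\hat\gamma=\{\sigma=\eta=0,\ |\xi|=1\}$. For small $\epsilon_0$, the conditions $|\sigma|,|\eta|,\big||\xi|-1\big|\le\epsilon_0$ thus define a compact neighbourhood of $\hat\gamma$ on which $\beta$ has constant sign.

Fix $\chi\in C_c^\infty((-\epsilon_0,\epsilon_0);[0,1])$ equal to $1$ near $0$. For $\psi\in C_c^\infty(-\epsilon_0,\epsilon_0)$, put
$$a_\psi=\psi(\sigma)\chi(\eta)\chi(|\xi|-1).$$
Then $Xa_\psi=\eta\beta a_{\psi'}$. Use quantizations with kernels supported in the region common to $S$ and $\Sigma_j$. The symbolic calculus gives, in operator norm,
$$[A,\operatorname{Op}_h(a_\psi)]=-2i\operatorname{Op}_h(\beta a_{\psi'})D_\phi+O_\psi(1).\tag{8}$$
Also, $[D_\phi,\operatorname{Op}_h(a)]=O_a(1)$ for each compactly supported symbol $a$.

**The commutator estimate.** Let $\tilde u=\operatorname{Op}_h(a_\chi)u$, regarded as a function on $\Sigma_j$. By (8), $A\tilde u=F_0+D_\phi F_1$ with $F_0,F_1$ bounded in $L^2$. For $N\ge1$ put
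$$v=\mathbf 1_{\{|D_\phi|>N\}}\tilde u,\qquad w=D_\phi^{-1}v,\qquad F=Aw.$$
Since $A$ commutes with $D_\phi$ on $\Sigma_j$, we have $Av=D_\phi F$. Moreover $\|v\|+\|F\|\le C$ and $\|w\|\le C/N$, with $C$ independent of $N$.

For $B=\operatorname{Op}_h(a_\psi)$,
$$\langle[A,B]w,v\rangle=\langle Bv,F\rangle+\langle[D_\phi,B]w,F\rangle-\langle BF,v\rangle.$$
Let $\mathfrak m_N$ be a semiclassical measure of $v$. Using (8) and letting $h\to0$, we obtain
$$\Big|\int\beta a_{\psi'}\,d\mathfrak m_N\Big|\le C\|\psi\|_\infty+C_\psi/N.$$
Given $L>0$, choose $\psi$ with $|\psi|\le1$, $\psi'\ge-1$ and $\psi'(0)=L$. It follows that
$$\mathfrak m_N(\hat\gamma)\le C/L+C_L/N.$$

The function $\tilde u-v$ has at most $2N+1$ angular modes. Its mass in a sector of angle $\epsilon$ is therefore $O(N\epsilon)$. So its semiclassical measures give no mass to $\hat\gamma$ away from the two points over the poles.

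The invariant measure $\mathfrak m$ gives no mass to those two points, and $a_\chi=1$ on $\hat\gamma$. Hence $\mathfrak m(\hat\gamma)\le2\mathfrak m_N(\hat\gamma)$. Letting $N\to\infty$ and then $L\to\infty$ gives $\mathfrak m(\hat\gamma)=0$, a contradiction. ∎

## 5. Proof of Theorem A

### The form of the damping

Apply Proposition 4 with $\delta\le1/2$ and $\pi\sqrt{2\delta}<T$. Shrink $\mathcal U$ so that its complement has nonempty interior. Choose $b_0\in C^\infty(S;[0,1])$ equal to $1$ outside $\mathcal U$ and to $0$ on a smaller open neighbourhood $\mathcal U'$ of $\Gamma$.

By (F2), every bounded $b\ge b_0$ satisfies (1). By [AL], it then has $\alpha(S,b)\ge1/2$.

Take $d$ so small that, for each $j$, the set $\mathcal T_d\subset\Sigma_j$ lies in $\mathcal U'$ under our identification. The discs $D$ of Lemma 3 all become the Euclidean disc $\{|x|<d\}$ about $o$.

Choose $x_*\in D$ on none of the lines $\mathbb R\theta_j$. Put $\rho_*=\frac14\min_j|x_*\cdot\theta_j^\perp|$ and, for $k\ge1$,
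$$x_k=4^{-k}x_*,\qquad\rho_k=4^{-k}\rho_*,\qquad D_k=B(x_k,2\rho_k)\subset D.$$
For each $j$, the projections of the discs $D_k$ onto $\mathbb R\theta_j^\perp$ are pairwise disjoint. We shall take
$$b=b_0+\sum_{k\ge1}b_k,\qquad b_k\in C_c^\infty(D_k;[0,1/k]).\tag{9}$$
Any such $b$ is continuous, takes values in $[0,1]$, and is smooth outside $o$.

Fix $k$, write $\rho=\rho_k$, and move the origin of the coordinates to $x_k$. Constants below may depend on $k$ and $M$. They do not depend on the admissible frequency $\lambda$ or on the functions $b_{k'}$ with $k'\ne k$.

### Waves with a common source

Let $p(s)=(\rho^2-s^2)_+^{15}$. Then $p''$ is a linear combination of $(\rho^2-s^2)_+^{13}$ and $(\rho^2-s^2)_+^{14}$. Also,
$$\int_{\mathbb R}(\rho^2-s^2-y^2)_+^{m-1/2}\,dy=C_m(\rho^2-s^2)_+^m,\qquad C_m>0.$$
So there is a real radial function $G\in C^{12}$, supported in $\{|x|\le\rho\}$, whose integral over every line at distance $|s|$ from the origin equals $-2p''(s)$.

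By (7), the pair $(c_jp,G)$ satisfies (4) on $\Sigma_j$ for every $j$. Apply Lemma 3 and multiply by a constant phase to account for the change of origin. Take complex conjugates for the directions $-\theta_j$. For each $\theta\in\Theta$ we obtain a function $U_\theta$, supported in $\mathcal U'$, with
$$\begin{aligned}A_\lambda U_\theta&=Ge^{i\lambda\theta\cdot x}+O_{L^2}(\lambda^{-1}),\\ U_\theta|_D&=c_\theta\,p(x\cdot\theta^\perp)\,e^{i\lambda\theta\cdot x}+O_{L^\infty}(\lambda^{-1}).\end{aligned}\tag{10}$$

### Concentrating the source

Put
$$r=\lambda^{-1/(M-30)}.$$
Let $Y$ be the $2\pi q\mathbb Z^2$-periodization of a constant multiple of $\mathbf 1_{B(0,r)}$. Its Fourier coefficient $\hat Y(\xi)$, for $\xi\in q^{-1}\mathbb Z^2$, depends only on $|\xi|$. Choose the constant so that $\hat Y=1$ on $\Theta$. This constant is $O(r^{-2})$, so $Y$ has $L^2$ norm $O(r^{-1})$ on a period cell.

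Define
$$Z(X)=\sum_{\xi\in q^{-1}\mathbb Z^2\setminus\Theta}\frac{\hat Y(\xi)}{|\xi|^2-1}e^{i\xi\cdot X}.$$
The denominators have modulus at least $q^{-2}$. On a period cell we therefore have $\|Z\|_{H^2}+\|Z\|_\infty\le C/r$, and
$$(-\Delta-1)Z=Y-\sum_{\theta\in\Theta}e^{i\theta\cdot X}.$$

Our quasimode is
$$u=\sum_{\theta\in\Theta}U_\theta+\lambda^{-2}G(x)Z(\lambda x).$$
By (10) and the product rule,
$$A_\lambda u=g+f,\qquad g=G(x)Y(\lambda x),\qquad\|g\|\le\frac Cr,\qquad\|f\|\le\frac C{\lambda r}.\tag{11}$$
On $D$,
$$u(x)=\sum_{\theta\in\Theta}c_\theta\,p(x\cdot\theta^\perp)\,e^{i\lambda\theta\cdot x}+O_{L^\infty}(\lambda^{-1}).\tag{12}$$
The cross terms in the $L^2(D)$ norm of this sum tend to zero by the Riemann–Lebesgue lemma. Hence $\|u\|\ge1/C$ for large $\lambda$.

### The quasimode is small on its source

Let $x\in\operatorname{supp}g$. Since $|x|\le\rho$,
$$p(x\cdot\theta^\perp)=\big(\rho^2-(x\cdot\theta^\perp)^2\big)^{15}$$
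is a polynomial in $\theta$ of degree at most $30$.

Also $\lambda x\in X+2\pi q\mathbb Z^2$ for some $|X|\le r$, so $e^{i\lambda\theta\cdot x}=e^{i\theta\cdot X}$ for every $\theta\in\Theta$. Expand this exponential to degree $M-31$. By (6), the Taylor polynomial contributes zero to (12). The remainder is $O(r^{M-30})=O(\lambda^{-1})$. Thus
$$|u|\le C/\lambda\quad\text{on }\operatorname{supp}g.$$

Since $u$ is continuous, we can choose $b_k$ as in (9), equal to $1/k$ on $\operatorname{supp}g$ and supported where $|u|\le2C/\lambda$.

On each $D_{k'}$ with $k'\ne k$, every term of the sum in (12) vanishes, because the projections of the discs are disjoint. Also $b_0u=0$. Whatever the other $b_{k'}$ are, it follows that
$$\lambda\|\sqrt b\,u\|\le C.$$

### Conclusion

We have $g=\sqrt b\,(\sqrt k\,g)$. Lemma 1 and (11) give
$$1\le C\Big(\frac{R(\lambda)}{\lambda r}+\frac1r\sqrt{\frac{R(\lambda)}\lambda}\Big).$$
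Hence $R(\lambda)\ge\lambda r^2/C_k$, with $C_k$ independent of $\lambda$ and of the other $b_{k'}$.

For each $k$, fix a sufficiently large admissible $\lambda_k\ge k$ with $\log\lambda_k\ge C_k$, and take the corresponding $b_k$. The single damping (9) then satisfies
$$R(\lambda_k)\ge\frac{\lambda_k^{\,1-2/(M-30)}}{\log\lambda_k}\qquad\text{for all }k.$$
By (F1), decay at rate $t^{-\alpha}$ forces $1/\alpha\ge2-2/(M-30)$. This is the inequality $\alpha\le\frac12+\frac1{2M-62}$. ∎

## 6. Proof of Theorem B

On a flat torus, we bound the order of the cancellation used above. Step 1 is a lattice argument of the kind used by Jaffard [J]. Deng [D] uses, in a weak limit, the fact that a quasimode and its free residual have disjoint supports; Steps 2 and 3 give a quantitative substitute. Bounds for exponential polynomials are applied to rough damping, in a different way, in [JS].

Write $\mathbb T=\mathbb R^2/\Lambda$, with normalized measure and frequency lattice $\Lambda^*$. Fix
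$$0<\kappa<\frac1M,\qquad0<\delta<\frac\kappa{4(1+\kappa)}.$$
We show that $R(\lambda)\le\lambda^{1-2\delta}$ for large $\lambda$. Since $\delta$ can be arbitrarily close to $1/(4M+4)$, the theorem then follows from (F1).

Suppose the bound fails along a sequence $\lambda\to\infty$. Put $K=\lambda^\delta$ and $\varepsilon=K\lambda^{-1/2}$. There are functions $u$ with $\|u\|=1$ and $\|P_\lambda u\|\le K^2/\lambda$. Taking the imaginary part of $\langle P_\lambda u,u\rangle$ gives $\|\sqrt b\,u\|\le K/\lambda$. Thus $F=A_\lambda u=P_\lambda u-i\lambda bu$ satisfies
$$\|F\|\le CK,\qquad\int|F||u|\le2\varepsilon^2.\tag{13}$$
All constants below are independent of $\lambda$.

### Step 1. Reduction to at most $2M$ waves

Choose $0\le\chi\in C_c^\infty(\omega)$ with $\hat\chi(0)=1$, and choose $R_0$ with $\sum_{|m|>R_0}|\hat\chi(m)|\le1/2$. In this section, $\Theta$ denotes the finite set of unit vectors perpendicular to some $m\in\Lambda^*$ with $0<|m|\le R_0$.

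For $\theta\in\Theta$, the group $\theta\cdot\Lambda^*$ is discrete. Let $\tau_\theta$ be an element of it nearest to $\lambda$. Put
$$\mathcal L_\theta=\{k\in\Lambda^*:k\cdot\theta=\tau_\theta\},\qquad\mathcal S=\{k\in\Lambda^*:\big||k|^2-\lambda^2\big|\le c_0\sqrt\lambda\}.$$
For a small fixed $c_0$ and large $\lambda$, we have three facts.

**(i)** If $k\in\mathcal S\cap\mathcal L_\theta$, then $|k-\lambda\theta|\le C\sqrt\lambda$. This follows from $\tau_\theta=\lambda+O(1)$.

**(ii)** The sets $\mathcal S\cap\mathcal L_\theta$ and $\mathcal S\setminus\mathcal L_\theta$ are at distance at least $c\sqrt\lambda$. Indeed, if $k$ is in the first and $k+m$ in the second, then $|m\cdot\theta|\ge c$, while
$$2\lambda\,\theta\cdot m+2(k-\lambda\theta)\cdot m+|m|^2=O(\sqrt\lambda).$$

**(iii)** Distinct points of $\mathcal S'=\mathcal S\setminus\bigcup_\theta\mathcal L_\theta$ are more than $R_0$ apart. To see this, let $k,k+m\in\mathcal S$ with $0<|m|\le R_0$, and take $\theta\perp m$. Then $|k\cdot\theta^\perp|\le Cc_0\sqrt\lambda+C$. Hence $\big||k\cdot\theta|-\lambda\big|\le Cc_0^2+o(1)$, which for small $c_0$ forces $k\in\mathcal L_\theta\cup\mathcal L_{-\theta}$.

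Let $u_\theta$ and $w$ be the Fourier projections of $u$ onto $\mathcal L_\theta$ and $\mathcal S'$. By (13), the part of $u$ outside $\mathcal S$ has norm $O(\varepsilon)$. Also $\|u\|_{L^2(\omega)}=O(\varepsilon)$.

Fix any $0\le\chi_1\in C_c^\infty(\omega)$. By (i) and (ii), the cross terms with weight $\chi_1$ between the different pieces of $\mathcal S$ are $O(\lambda^{-\infty})$. Therefore
$$\int\chi_1|w|^2+\sum_{\theta\in\Theta}\int\chi_1|u_\theta|^2=O(\varepsilon^2).\tag{14}$$
By (iii), $\int\chi|w|^2\ge\frac12\|w\|^2$. So $\|w\|=O(\varepsilon)$.

The function $|u_\theta|$ is constant on the closed geodesics of direction $\theta$. If all of these meet $\omega$, compactness gives a $\chi_1$ with positive average on each of them. Then (14) gives $\|u_\theta\|=O(\varepsilon)$.

Let $\Theta_0$ be the set of remaining directions, so that $|\Theta_0|\le2M$. Using (i), we obtain
$$\Big\|u(\cdot+y/\lambda)-\sum_{\theta\in\Theta_0}e^{i\theta\cdot y}u_\theta\Big\|\le C\varepsilon\qquad(y\in\mathbb R^2,\ |y|\le1).\tag{15}$$
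After passing to a subsequence, some fixed $\theta_0\in\Theta_0$ satisfies $\|u_{\theta_0}\|\ge c$.

### Step 2. A strip where the source is not small

We claim that there is a strip $\Omega$ of direction $\theta_0$, depending on $\lambda$, such that
$$\int_\Omega|F|\ge c,\qquad\int_\Omega|u_{\theta_0}|^{-\kappa}\le C.\tag{16}$$

Write $u_{\theta_0}=e^{i\tau_{\theta_0}x\cdot\theta_0}v(s)$, where $s=x\cdot\theta_0^\perp$. The closed geodesics of direction $\theta_0$ are parametrized by $s$ modulo a fixed $L$, and $|v|$ is $L$-periodic. Averaging the equation along them gives
$$-v''-Ev=H,\qquad E=\lambda^2-\tau_{\theta_0}^2,$$
where $|H(s)|$ is at most the average of $|F|$ over the geodesic $s$.

By (14), $\|v\|_{L^2(I_0)}\to0$ on a fixed interval $I_0$ of length at most $L$. Let $|v|$ attain its maximum $a\ge c$ at $s_0$.

It suffices to find an interval $I$ of length at most $2L$ with $\int_I|H|\ge c$ and $\int_I|v|^{-\kappa}\le C$. One of the two halves of $I$ then gives (16).

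*Case $E\le1/(2L^2)$.* Let $s_1>s_0$ be the first point where $|v|=a/2$, and put $I=[s_0,s_1]$. Then $|I|\le L$, and on $I$,
$$|v|''\ge\frac{\operatorname{Re}(\bar vv'')}{|v|}\ge-\frac a{2L^2}-|H|.$$
Since $|v|'(s_0)=0$, integrating twice gives $\int_I|H|\ge a/(4L)$. Also $|v|\ge a/2$ on $I$.

*Case $E=\zeta^2>1/(2L^2)$, with $\zeta>0$.* Put $V=(v,v'/\zeta)$. Let $V_0$ be the corresponding vector for the homogeneous solution with the same data at $s_0$. Its length is a constant $a_1\ge a$, and Duhamel's formula gives
$$|V(s)-V_0(s)|\le\zeta^{-1}\int_{s_0}^s|H|.$$
The first component of $V_0$ has $L^2$ norm at least $ca_1$ on every translate of $I_0$, uniformly in $\zeta$. Since $v$ is small on a translate contained in $[s_0,s_0+2L]$, we get $\int_{s_0}^{s_0+2L}|H|\ge c\zeta a_1$.

Choose $I=[s_0,s_1]$ with $\int_I|H|=c_1\zeta a_1$, where $c_1\le1/10$ is small and fixed. Divide $I$ into $O(\zeta)$ intervals of length at most $1/(10\zeta)$.

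On each of them, $V$ stays within $a_1/5$ of a fixed vector of length $a_1$. Thus either $|v|\ge a_1/2$ throughout, or $\operatorname{Re}(e^{i\varphi}v')\ge\zeta a_1/2$ throughout for some constant $\varphi$. Since $\kappa<1$, in both cases the interval contributes at most $C/\zeta$ to $\int_I|v|^{-\kappa}$. This proves (16).

### Step 3. The set where $u$ is small

For $0\ne\mathbf a\in\mathbb C^{\Theta_0}$, put $T_{\mathbf a}(y)=\sum_\theta a_\theta e^{i\theta\cdot y}$. We claim that
$$\big|\{|y|\le1:|T_{\mathbf a}(y)|\le\eta\}\big|\le C(\eta/|\mathbf a|)^\kappa\qquad(\eta>0).\tag{17}$$

Polynomials of degree at most $M$ interpolate arbitrary values on $\Theta_0$. Indeed, all points but a given one can be covered by at most $M$ chords or tangents of the unit circle that miss the given point. Consequently, at every $y$, some derivative of $T_{\mathbf a}$ of order $j\le M$ is nonzero. Hence some $j$-th directional derivative of its real or imaginary part is nonzero.

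Now use the standard sublevel estimate: if a real function $f$ satisfies $|f^{(j)}|\ge c$ on an interval, with $j\ge1$, then $|\{|f|\le\eta\}|\le C\eta^{1/j}$ there. Compactness of $\{|\mathbf a|=1,\ |y|\le1\}$ and Fubini's theorem give (17), since $\kappa<1/M$.

Let $\mathcal Z=\{x\in\Omega:|u(x)|\le\eta\}$. Translation by $y/\lambda$ changes $\Omega$ by a set of measure $O(1/\lambda)$. By (15) and Chebyshev's inequality, for each $|y|\le1$,
$$|\mathcal Z|\le\frac C\lambda+\frac{C\varepsilon^2}{\eta^2}+\Big|\Big\{x\in\Omega:\Big|\sum_{\theta\in\Theta_0}e^{i\theta\cdot y}u_\theta(x)\Big|\le2\eta\Big\}\Big|.$$
Average over $y$ and apply (17) and (16). This gives
$$|\mathcal Z|\le C\big(\lambda^{-1}+\varepsilon^2\eta^{-2}+\eta^\kappa\big).$$

Finally, (13) and (16) yield
$$c\le\int_\Omega|F|\le\|F\|\,|\mathcal Z|^{1/2}+\frac1\eta\int|F||u|\le C\Big(\varepsilon+\frac{K\varepsilon}\eta+K\eta^{\kappa/2}+\frac{\varepsilon^2}\eta\Big).$$
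Take $\eta=K\varepsilon\log\lambda$. Then
$$K\eta^{\kappa/2}=\lambda^{\delta(1+\kappa)-\kappa/4}(\log\lambda)^{\kappa/2}\to0,$$
and the other three terms also tend to zero. This contradiction proves Theorem B. ∎
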